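\documentclass[aip,jmp,onecolumn,notitlepage]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{statement}[theorem]{Statement}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\KL{\mathop{\rm KL}\nolimits}
\def\sgn{\mathop{\rm sgn}\nolimits}
\def\Law{\mathop{\rm Law}\nolimits}
\def\pN{p_{\rm N}}
\def\Pf{{\bf P}_{\rm fail}}

\begin{document}

\title{Toric codes are decodable up to the Nishimori point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider toric codes with independent bit-flip errors of probability $p$, and the $\pm J$ Ising model on the Nishimori line which describes their optimal decoding. Let $\pN$ be the point where the spontaneous magnetization on the infinite lattice $\Z^D$ disappears. We prove that for every $D\ge2$ and every $p<\pN$, decoding on a torus of side $L$ fails with probability at most $\exp(-cL^{D-1})$. For $D=2$ and $p\ge\pN$ the failure probability is at least an inverse power of $L$, so that $\pN$ is exactly the threshold for exponential error suppression. The main step is an analogue of the Grimmett--Marstrand theorem for this frustrated model, proved with entropy in place of correlation inequalities. It also gives a polynomial-time algorithm for $\Z_2$ synchronization on $\Z^D$ up to the information-theoretic threshold, and proves a conjecture of El Alaoui.
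\end{abstract}
\maketitle

\section{Introduction}

A quantum memory is useful when its logical error rate falls rapidly with the size of the code. Much of what is known about the largest noise level that allows this comes from maps to statistical mechanics. The prototype is due to Dennis, Kitaev, Landahl, and Preskill\cite{DKLP}. For the toric code with independent bit flips, the probabilities of the error classes compatible with a syndrome are partition functions of the $\pm J$ Ising model on the Nishimori line\cite{Nishimori}. The map is exact: optimal decoding succeeds when the free energy of a domain wall wrapped around the torus diverges. The decoding threshold is then customarily identified\cite{DKLP,WHP} with the Nishimori point $\pN$, where ferromagnetic order is lost along this line. Numerically, $\pN\approx0.109$ in two dimensions and $\pN\approx0.233$ in three\cite{PPV,HPPV}.

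This identification compares a homological property of finite graphs with a bulk property of an infinite one. Woolls and Pryadko\cite{WP} examined the same comparison for erasure errors, where the bulk model is percolation, and proved that the two thresholds agree when the code distance is superlogarithmic. For Pauli errors they quote $\pN$ as an upper bound, describe equality as a widely held belief, and ask how far their results extend to Ising models.

What has to be shown is that a spontaneous magnetization, however small, makes domain walls expensive. For the ferromagnetic Ising model this was proved by Lebowitz and Pfister\cite{LP}. The stronger local form, known as supercritical sharpness, is the Grimmett--Marstrand theorem\cite{GM} for percolation and Bodineau's theorem\cite{Bodineau} for the Ising ferromagnet; see Refs.~\onlinecite{DERST,GKPPS} for recent extensions. These proofs use positive correlations and monotonicity in the boundary conditions, both of which are destroyed by frustration. As far as we know, the published proofs of decodability\cite{DKLP,KP} are counting arguments that require $p$ to be small.

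The closest earlier work concerns $\Z_2$ synchronization, the problem of estimating the relative sign of two distant spins from noisy products of neighboring spins. Abbe et al.\cite{AMMSS} solved it efficiently on $\Z^D$ for small $p$. El Alaoui\cite{ElAlaoui} asked whether this can be done up to the information-theoretic threshold. He gave an algorithm which needs additional long-range observations and an unproved regularity assumption, and he conjectured that its threshold equals that of Ref.~\onlinecite{AMMSS}.

In this work we prove the missing implication in all dimensions $D\ge2$. First, we show that below $\pN$ the ordered state in a large box can be reconstructed, up to a global sign, from the couplings in a box of comparable size (Theorem~\ref{th:local}). Second, we deduce that for every $p<\pN$ the toric code can be decoded in polynomial time, with failure probability exponentially small in $L^{D-1}$ (Theorem~\ref{th:decode}). Third, for $D=2$ we prove a power-law lower bound on the failure probability at every $p\ge\pN$ (Theorem~\ref{th:converse}). Thus, in two dimensions, $p<\pN$ is necessary and sufficient for exponential error suppression. It is also necessary and sufficient for decodability of all sequences of rectangular tori with superlogarithmic distance. Finally, we answer El Alaoui's question for $\Z_2$ and prove his conjecture (Corollary~\ref{th:sync}).

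Section~\ref{sec:def} fixes the notation. The results are stated and explained in Sec.~\ref{sec:results}, and their limitations are discussed in Sec.~\ref{sec:concl}. The proofs are in the Appendix; they use only textbook probability and information theory, and the polynomial-time solvability of minimum-weight matching.

\section{Definitions}
\label{sec:def}

\subsection{Toric codes}

We write binary variables as signs and multiply configurations componentwise. For a configuration $\sigma$ on the vertices of a graph, its \emph{coboundary} is $(\nabla\sigma)_{uv}=\sigma_u\sigma_v$. We denote by $\mu_p$ the law of independent signs equal to $-1$ with probability $p$, where always $0<p<1/2$.

On the torus $\mathcal T=\Z_{L_1}\times\dots\times\Z_{L_D}$, the \emph{syndrome} of an edge configuration is the list of its products around plaquettes. A \emph{cocycle} is a configuration with trivial syndrome. Up to a coboundary, a cocycle is determined by its $D$ \emph{holonomies}, the products along the coordinate loops.

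The toric code has qubits on edges, $X$ generators on vertices, and $Z$ generators on plaquettes. A decoder receives the syndrome of a bit-flip error $\eta\sim\mu_p$ and returns $\hat\eta$. It succeeds if $\hat\eta\eta$ is a coboundary. We write $\Pf(\mathcal T,p)$ for the smallest possible failure probability, attained by maximum-likelihood decoding. For $D=2$, phase flips give an equivalent problem by duality. For $D>2$, we are considering the sector with membrane-like logical operators, whose weight on a torus of side $L$ is at least $L^{D-1}$.

\subsection{Ising model on the Nishimori line}

Under the law $\Prob_p$, the spins $\sigma_u$, $u\in\Z^D$, are independent and uniform, $\eta\sim\mu_p$ is independent of them, and the couplings are $J=\eta\nabla\sigma$. Given $J$, the spins form an Ising model with these couplings at the inverse temperature $\frac12\ln[(1-p)/p]$.

Let $\Lambda_N=\{-N,\dots,N\}^D$ and $\partial\Lambda_N=\Lambda_N\setminus\Lambda_{N-1}$. For a box $B$, $J_B$ denotes the couplings with both ends in $B$. We use the normalized scalar product $\langle F,G\rangle_B=|B|^{-1}\sum_{u\in B}F_uG_u$, its norm $\|\cdot\|_B$, and the convention $\sgn0=1$.

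Let $\mathcal F_u^R$ be generated by all couplings and by the spins outside $u+\Lambda_R$, and let $\mathcal F^\infty=\bigcap_R\mathcal F_u^R$. The local magnetizations are
\[
M_u^R=\E_p(\sigma_u\mid\mathcal F_u^R),\qquad M_u=\E_p(\sigma_u\mid\mathcal F^\infty).
\]
The function $M_u^R(\sigma,J)$ depends only on the variables in $u+\Lambda_{R+1}$, and it is gauge covariant:
\begin{equation}
M_u^R(g\sigma,J\nabla g)=g_u\,M_u^R(\sigma,J).
\label{eq:gauge}
\end{equation}
In particular, it is odd in $\sigma$. By Eq.~(\ref{eq:gauge}), $m_R(p)\equiv\E_p[(M_0^R)^2]=\E_p[\sigma_0M_0^R]$ is the usual disorder-averaged magnetization of the $\pm J$ model with plus boundary conditions. As $R\to\infty$, it decreases to the spontaneous magnetization $m(p)=\E_p[M_0^2]$. Since adding noise can only remove information, $m(p)$ is non-increasing. The \emph{Nishimori point} is
\[
\pN=\sup\{p:m(p)>0\}.
\]
It is known that $0<\pN<1/2$ for $D\ge2$, by a Peierls argument\cite{HM} and by comparison with percolation\cite{AMMSS}.

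We use two elementary facts. By orthogonality of conditional expectations, if $\mathcal F^\infty\subseteq\mathcal F\subseteq\mathcal F_u^R$ and $Y=\E_p(\sigma_u\mid\mathcal F)$, then
\begin{equation}
\E_p(Y-M_u)^2+\E_p(Y-M_u^R)^2=m_R-m.
\label{eq:sandwich}
\end{equation}
By the Markov property, this applies when we condition on the couplings in a box containing $u+\Lambda_{R+1}$ and on the boundary spins of that box. Further, the stationary field $(M_u^R)^2$ has a finite range of dependence and approximates $M_u^2$. Therefore, for growing cubes $B$,
\begin{equation}
\|M\|_B^2\to m(p)\quad\text{in probability}.
\label{eq:lln}
\end{equation}

\subsection{Entropy and additional noise}

We write $H$, $I$, and $\KL$ for entropy, mutual information, and relative entropy, with natural logarithms, and $h$ for the binary entropy function. Inside $\KL$, a random variable stands for its law. For any random variables $\eta$ and $U$,
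\begin{equation}
\E\KL\bigl(\Law(\eta\mid U)\,\|\,\mu\bigr)=\KL(\eta\|\mu)+I(U;\eta).
\label{eq:conditioning}
\end{equation}

Given $p<q<1/2$, define $\gamma$ by $(1-2p)(1-2\gamma)=1-2q$. Under $\Prob_{p,q}$ we add to $\Prob_p$ an independent noise $\xi\sim\mu_\gamma$ and set $\tilde J=J\xi$. Then $(\sigma,\tilde J)$ has the law $\Prob_q$. The corresponding magnetizations are denoted $\tilde M^R$ and $\tilde M$.

\section{Decoding in the ferromagnetic phase}
\label{sec:results}

\subsection{Local reconstruction of the ordered state}

The condition $m(p)>0$ says that a spin can be estimated if all spins on a distant boundary are given. A decoder has no boundary spins. We measure what it can do without them by
\begin{equation}
\Delta_p(W,N)=\min_F\,\E_p\min_{\alpha=\pm1}\bigl\|F(J_{\Lambda_N})-\alpha M\bigr\|_{\Lambda_W}^2,
\label{eq:Delta}
\end{equation}
where $F$ takes values in $[-1,1]^{\Lambda_W}$. Randomized functions $F$ give the same minimum.

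Call $p$ \emph{regular} if the function $I_n(p)=I(\sigma_{\partial\Lambda_n};J_{\Lambda_n})$ satisfies $\liminf_n n^{-D}|I_n'(p)|=0$. At such $p$, a distant boundary supplies nothing but the global sign:

\begin{lemma}
\label{th:frames}
Almost every $p$ is regular. Let $p$ be regular and $p<q<1/2$. For every cube $B$ and $\epsilon>0$ there are functions $G,\tilde G$ of finitely many of the variables $(J,\tilde J)$ such that
\[
\E_{p,q}\min_{\alpha=\pm1}\bigl(\|M-\alpha G\|_B^2+\|\tilde M-\alpha\tilde G\|_B^2\bigr)\le\epsilon .
\]
\end{lemma}

This is a boundary-versus-volume argument of a familiar kind, cf.~Ref.~\onlinecite{EAM}. It gives $\Delta_p(W,N)\to0$ as $N\to\infty$ with $W$ fixed. Renormalization requires the ratio $N/W$ to remain bounded, and this is our main result.

\begin{theorem}
\label{th:local}
For $D\ge2$ and every regular $p<\pN$, $\ \lim_{W\to\infty}\Delta_p(W,6W)=0$.
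\end{theorem}

The proof conditions the noise on unlikely events. The next lemma says that a little extra noise can restore the product law exactly, while destroying a fixed fraction of the information about any chosen variable.

\begin{lemma}
\label{th:noise}
For $p<q<1/2$ there are $\kappa\in(0,1)$ and $C_0\ge1$ with the following property. Let $\eta,\eta'$ be sign configurations on a finite edge set, both functions of a finite-valued random variable $Y$, and let $\Phi=\KL(\eta\|\mu_p)+\KL(\eta'\|\mu_p)$. Then there is a random configuration $\xi$, coupled to $Y$, such that
\begin{enumerate}
\item[(i)] $\eta'\xi$ has the law $\mu_q$;
\item[(ii)] each of the pairs $(\eta,\xi)$ and $(\eta',\xi)$ has relative entropy at most $C_0\Phi$ with respect to $\mu_p\otimes\mu_\gamma$;
\item[(iii)] $H(U\mid\eta\xi)\ge\kappa H(U)-C_0\Phi$ for every function $U$ of $Y$.
\end{enumerate}
\end{lemma}

Its ingredients are known: strong data processing\cite{AG}, and a sequential coupling in the manner of Marton\cite{Marton}, which here plays the role that reverse hypercontractivity plays in Ref.~\onlinecite{LHV}.

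A \emph{hint for $(q,N)$ of size $s$ and error $\epsilon$} consists of a random variable $a$ with at most $e^s$ values, coupled to $(\sigma,J)\sim\Prob_q$, and of functions $\psi_u(J_{\Lambda_{2N}},a)\in[-1,1]$ such that
\[
\E(\psi_u-M_u)^2\le\epsilon\quad\text{for every }u\in\Lambda_N.
\]
The key step is that a short hint becomes unnecessary when the noise is lowered.

\begin{statement}
\label{th:hint}
Let $p<q<\pN$ with $p$ regular, and let $\theta>0$. There are $\epsilon,c,W_0>0$ such that the following holds for $W_0\le W\le N/2$. If there is a hint for $(q,N)$ of error $\epsilon$ and size $s$, with
\[
s+1\le c\,N^DW^{-11/10},
\]
then $\Delta_p(W,3N)\le\theta$.
\end{statement}

The idea is as follows. Suppose two spin configurations are both plausible for the same couplings, but differ by a domain wall. Extra noise destroys a fixed fraction of the information about the position of the wall, yet the position can still be read off with the hint. Hence this position has little entropy, and we can afford to condition on it. Doing so locates the wall $K$ times more precisely, while the relative entropy paid grows by a factor \emph{independent of $K$}. After $\log_KW$ rounds, the wall passes between many prescribed pairs of adjacent cells at a small cost per pair. Lemma~\ref{th:frames} rules this out.

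Theorem~\ref{th:local} follows by applying Statement~\ref{th:hint} twice. The first hint is the list of boundary spins. The second is one sign for each box of side about $N^{4/5}$. This reduction of ambiguity in stages was suggested by the sprinkling argument of Benjamini and Tassion\cite{BT}.

\subsection{Decoding threshold}

\begin{theorem}
\label{th:decode}
Let $D\ge2$ and $p<\pN$. There is $c>0$ such that, for all large $L$,
\[
\Pf(\Z_L^D,p)\le\exp(-cL^{D-1}).
\]
For $D=2$, also $\Pf(\Z_L\times\Z_{L'},p)\le L'e^{-cL}$ for all $L'\ge L$. Both bounds are attained by a randomized polynomial-time decoder.
\end{theorem}

The decoder applies the rule $F$ from Theorem~\ref{th:local} in overlapping boxes and compares neighboring boxes by the sign of their overlap, as in Ref.~\onlinecite{ElAlaoui}. It then runs minimum-weight matching on the coarse lattice, where the noise is as weak as we wish.

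In two dimensions we also have a converse.

\begin{theorem}
\label{th:converse}
Let $D=2$ and $p\ge\pN$. There is $c\in(0,1)$ such that, for all $L'\ge L\ge3$,
\[
\Pf(\Z_L\times\Z_{L'},p)\ge\tfrac12\Bigl[1-\bigl(1-cL^{-32}\bigr)^{\lfloor L'/L\rfloor}\Bigr].
\]
\end{theorem}

We have not optimized the exponent. Taking $L'=L$ and $L'=L^{33}$, and combining with Theorem~\ref{th:decode}, we immediately get

\begin{corollary}
\label{th:threshold}
For $D=2$, the following are equivalent:
\begin{enumerate}
\item[(i)] $p<\pN$;
\item[(ii)] $\Pf(\Z_L^2,p)$ decays exponentially with $L$;
\item[(iii)] $\liminf_{L\to\infty}L^{32}\,\Pf(\Z_L^2,p)=0$;
\item[(iv)] $\Pf(\mathcal T_t,p)\to0$ for every sequence of rectangular tori whose distances $d_t$ and numbers of edges $n_t$ satisfy $d_t/\ln n_t\to\infty$.
\end{enumerate}
\end{corollary}

The equivalence of (i) and (iv) is a counterpart, for Pauli errors, of the superlogarithmic-distance theorem of Ref.~\onlinecite{WP}. For the tori $\Z_L\times\Z_{L^{33}}$, the failure probability tends to zero if and only if $p<\pN$.

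\subsection{Synchronization threshold}

The threshold $\tilde p_{\rm s}$ of Ref.~\onlinecite{AMMSS} is the supremum of those $p$ for which
\[
\liminf_{|u-v|\to\infty}\E_p\bigl[\E_p(\sigma_u\sigma_v\mid J)^2\bigr]>0 .
\]
In Ref.~\onlinecite{ElAlaoui}, one also observes $Y_{uv}=(\lambda/|\Lambda_L|)^{1/2}\sigma_u\sigma_v+\zeta_{uv}$ for all pairs in $\Lambda_L$, with independent standard Gaussians $\zeta_{uv}$. The threshold $p_{\rm s}$ is the supremum of those $p$ for which
\[
\lim_{\lambda\downarrow0}\,\limsup_{L\to\infty}\frac1{|\Lambda_L|^2}\sum_{u,v\in\Lambda_L}\E\bigl[\E(\sigma_u\sigma_v\mid J_{\Lambda_L},Y)^2\bigr]>0 .
\]
The conjecture made there is that $p_{\rm s}=\tilde p_{\rm s}$.

\begin{corollary}
\label{th:sync}
For every $D\ge2$, $\ p_{\rm s}=\tilde p_{\rm s}=\pN$. For every $p<\pN$ there are $c,L_0>0$ and a randomized polynomial-time algorithm which, given only $J_{\Lambda_L}$, returns signs $S_{uv}$ with $\E[S_{uv}\sigma_u\sigma_v]\ge c$ for all $u,v\in\Lambda_{L-L_0}$ such that $\|u-v\|_\infty\ge L_0$.
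\end{corollary}

\section{Conclusions}
\label{sec:concl}

We have shown that toric codes are decodable, with a failure probability of surface order, at every noise level below the Nishimori point. The proof needs no correlation inequalities. It uses the fact that on the Nishimori line the Gibbs measure is a posterior distribution, so that adding noise can only remove information.

Three limitations should be stated. On square tori with $p\ge\pN$, we prove only a power-law lower bound on the failure probability, and not that it stays away from zero. For $D\ge3$ we prove no converse to Theorem~\ref{th:decode}, although the synchronization threshold is identified in all dimensions. Finally, our decoder uses a finite look-up table which depends on $p$, and we have no bound on its size as $p\to\pN$.

An important open problem is the extension to noisy syndrome measurements. The corresponding random-plaquette gauge model\cite{DKLP,WHP} has no local order parameter, so the labels used in our proof are not available. Another is the case of non-amenable graphs, where the boundary spins are no longer a short hint.

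\appendix
\section*{Appendix: The proofs}

\subsection{Proof of Lemma \ref{th:frames}}

The function $I_n$ is smooth, non-negative, non-increasing, and $O(n^{D-1})$. Hence $\int n^{-D}|I_n'|\,dp\to0$, and Fatou's lemma shows that almost every $p$ is regular.

Fix a regular $p$ and put $\epsilon'=\epsilon/16$. Choose $R$ with $m_R-m\le\epsilon'$ at both $p$ and $q$, and let $A=B+\Lambda_{R+1}$. We claim that there is a cube $\Lambda\supseteq A$, with boundary spins $\Sigma$, such that
\begin{equation}
\E\,d_{\rm TV}\bigl(\Law(\nabla\sigma_A\mid J_\Lambda,\Sigma),\ \Law(\nabla\sigma_A\mid J_\Lambda)\bigr)\le\epsilon'.
\label{eq:tv}
\end{equation}

Work first in $\Lambda_n$. Write $1-2p=e^{-2t}$, so that each coupling flips at unit rate in $t$. Let $\phi(J)=\Prob(J\mid\Sigma)/\Prob(J)$, and let $\rho_e=\phi(J^e)/\phi(J)$, where $J^e$ is $J$ with the edge $e$ flipped. Differentiating $I_n=\E\ln\phi$ gives
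\[
-\frac{dI_n}{dt}=\sum_e\E\,[\rho_e-1-\ln\rho_e].
\]
The terms are non-negative, and $\Lambda_n$ contains order $n^D$ disjoint translates of $A$. By regularity, along a subsequence of $n$ we can choose a translate on whose edges $\rho_e\to1$ in probability. Shift coordinates so that this translate is $A$, and call the shifted box $\Lambda$.

Let $J'$ be the remaining couplings of $\Lambda$, and $k$ the number of edges of $A$. Given $(J',\Sigma)$, every value of $J_A$ has probability at least $p^k$. Thus $\rho_e\to1$ in probability simultaneously for all values of $J_A$. The ratio of the conditional laws of $J_A$ given $(J',\Sigma)$ and given $J'$ is proportional to $\phi$, so the distance between these laws tends to zero in probability. They are the images of the corresponding laws of $\nabla\sigma_A$ under the noise matrix, which is fixed and invertible. Hence the distance between the latter laws also tends to zero. Further conditioning on $J_A$ reweights both by the same function with values in $[p^k,1]$. This proves Eq.~(\ref{eq:tv}).

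Now use fresh randomness to draw $\sigma^1$ from the law of $\sigma_\Lambda$ given $(J_\Lambda,\Sigma)$, and $\sigma^2$ from its law given $J_\Lambda$. By Eq.~(\ref{eq:tv}), they can be coupled so that $\sigma^2=\pm\sigma^1$ on $A$ with probability at least $1-\epsilon'$. On $\Lambda$, the triple $(\sigma^1,J,\tilde J)$ has the same law and the same boundary spins as $(\sigma,J,\tilde J)$. By Eq.~(\ref{eq:sandwich}), for $u\in B$, both $M_u^R(\sigma^1,J)$ and $M_u$ differ from $\E(\sigma_u\mid J_\Lambda,\Sigma)$ by at most $\epsilon'$ in mean square. They therefore differ from each other by at most $4\epsilon'$. The same holds with tildes.

Since the magnetizations are odd, $G=M^R(\sigma^2,J)$ and $\tilde G=\tilde M^R(\sigma^2,\tilde J)$ have total error at most $8\epsilon'+8\epsilon'=\epsilon$. Given $(\sigma,J,\tilde J)$, the law of $\sigma^2$ depends only on $J_\Lambda$. Thus $(G,\tilde G)$ is a randomized function of $(J_\Lambda,\tilde J_\Lambda)$, and some deterministic function does at least as well. \qed

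\subsection{Proof of Lemma \ref{th:noise}}

Define $\kappa$ and $p'$ by $(1-\kappa)^2=1-2\gamma$ and $1-2p'=(1-2p)(1-\kappa)$, so that $p<p'<q$. We construct $\xi=\xi_1\xi_2$, where $\xi_1\sim\mu_{\kappa/2}$ is independent of $Y$.

Let $\zeta=\eta'\xi_1$. By data processing, $\KL(\zeta\|\mu_{p'})\le\Phi$. Order the edges, and put $t_e=\Prob(\zeta_e=-1\mid\zeta_{<e})$. Given $(Y,\xi_1)$, choose the signs $\xi_{2,e}$ independently, as follows.
\begin{itemize}
\item If $t_e\le(p'+q)/2$, let $\xi_{2,e}=-1$ with probability $(q-t_e)/(1-2t_e)$.
\item Otherwise, choose $\xi_{2,e}$ so that $\zeta_e\xi_{2,e}=-1$ with probability $q$.
\end{itemize}
Given $\zeta_{<e}$, the signs $\xi_{2,<e}$ are independent of $\zeta_e$. In both cases, therefore, $\Prob(\zeta_e\xi_{2,e}=-1\mid\zeta_{<e},\xi_{2,<e})=q$. This proves (i).

In the first case the flip probability is a Lipschitz function of $t_e$, equal to $\kappa/2$ at $t_e=p'$. In the second case $t_e-p'\ge(q-p')/2$. In either case, the conditional law of $\xi_{2,e}$ has relative entropy at most $2C_1(t_e-p')^2$ with respect to $\mu_{\kappa/2}$, for some $C_1=C_1(p,q)$. Pinsker's inequality and the chain rule give
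\begin{equation}
\E\KL\bigl(\Law(\xi_2\mid Y,\xi_1)\,\|\,\mu_{\kappa/2}\bigr)\le C_1\KL(\zeta\|\mu_{p'})\le C_1\Phi .
\label{eq:xi2}
\end{equation}
By the chain rule and data processing, (ii) holds with $C_0=1+C_1$.

Multiplication by $\xi_1$ keeps each sign with probability $1-\kappa$, and otherwise replaces it by a uniform sign. For any law $\nu$, expand $\KL(\nu\|\mu_p)=\sum_ek_e$ by the chain rule. By convexity, the marginal of $\nu$ on an edge set $S$ has relative entropy at most $\sum_{e\in S}k_e$. Averaging over the set of kept edges, we see that the image of $\nu$ has relative entropy at most $(1-\kappa)\KL(\nu\|\mu_p)$ with respect to $\mu_{p'}$. Apply this to $\nu=\Law(\eta\mid U)$, and use Eq.~(\ref{eq:conditioning}) on both sides:
\[
I(U;\eta\xi_1)\le(1-\kappa)\bigl[\Phi+H(U)\bigr].
\]
Finally, $I(U;\eta\xi)\le I(U;\eta\xi_1)+I(Y,\xi_1;\xi_2)$, and the last term is at most $C_1\Phi$ by Eq.~(\ref{eq:xi2}). This proves (iii). \qed

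\subsection{Proof of Statement \ref{th:hint}}

Fix $\vartheta\in(0,1/2]$. It suffices to prove $\Delta_p(W,3N)\le C_D\vartheta$, with $C_D$ depending only on $D$.

\emph{Step 1: constants and good cells.} Take $\kappa$ and $C_0$ from Lemma~\ref{th:noise}, and set
\begin{gather*}
\tau=\min\bigl(\sqrt{m(q)}/5,\sqrt\vartheta\,\bigr),\qquad A_0=1+4C_0/\kappa,\qquad A=34A_0/\vartheta^2,\\
K=\lceil A^{10}\rceil,\qquad \delta=\frac{\vartheta^2}{128(K+1)} .
\end{gather*}
Choose $\epsilon_1\in(0,\delta]$ with $h(\epsilon_1)\le\kappa\delta/2$, and let $\epsilon=(\tau\epsilon_1/3)^2$. Note that $5\epsilon<\vartheta$.

Divide $\Z^D$ into \emph{cells} $B_x=rx+\{0,\dots,r-1\}^D$. Let $B_x^+$ be the cube of $3^D$ cells centered on $B_x$. Take functions from Lemma~\ref{th:frames} for the cube $B_0^+$, and let $G^x,\tilde G^x$ be their translates. Call $x$ \emph{good} for $(\sigma,J,\tilde J)$ if there is a sign $\alpha$ such that, on every cell $B\subset B_x^+$,
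\begin{equation}
\|M^R-\alpha G^x\|_B\le\tau,\quad\|\tilde M^R-\alpha\tilde G^x\|_B\le\tau,\quad\|M^R\|_B\ge4\tau,\quad\|\tilde M^R\|_B\ge4\tau .
\label{eq:good}
\end{equation}
We have $m(p)\ge m(q)\ge25\tau^2$. Choosing first $r$ by Eq.~(\ref{eq:lln}), then $G$ and $\tilde G$, and then $R$, we can make the $\Prob_{p,q}$-probability of a good cell at least $1-\epsilon$. We also require $m_R-m\le\epsilon$ at $p$ and at $q$.

Goodness of $x$ depends only on the variables within a fixed distance from $B_x$. Let $W_0$ exceed both this distance and $r$. Color the cells with a finite number $\chi$ of colors, so that the events for cells of one color depend on disjoint sets of the variables $(\sigma,\eta,\xi)$. From now on all configurations live on $\Lambda_{2N}$, and all cells lie in $\Lambda_N$.

\emph{Step 2: ensembles and labels.} An \emph{ensemble} is any law $Q$ of a pair $(\eta,f)$, consisting of an edge configuration and a vertex configuration. Take an independent uniform $\sigma$, and put
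\[
\sigma'=\sigma f,\qquad\eta'=\eta\nabla f,\qquad J=\eta\nabla\sigma=\eta'\nabla\sigma' .
\]
Thus $\sigma$ and $\sigma'$ are two explanations of the same couplings. The \emph{cost} of $Q$ is $\Phi=\KL(\eta\|\mu_p)+\KL(\eta'\|\mu_p)$. The \emph{label} of a cell is
\[
U_x=\sgn\bigl\langle M^R(\sigma,J),M^R(\sigma',J)\bigr\rangle_{B_x}.
\]
By Eq.~(\ref{eq:gauge}), the labels are functions of $Y=(\eta,f)$.

Take $\xi$ from Lemma~\ref{th:noise}, keeping $\sigma$ independent of $(Y,\xi)$, and let $\tilde J=J\xi$. Then $\sigma'$ is also uniform and independent of $(Y,\xi)$. Let $b_x$ be the probability that $x$ fails to be good for at least one of the triples $(\sigma,J,\tilde J)$ and $(\sigma',J,\tilde J)$. Apply the entropy inequality $\E_\nu Z\le\KL(\nu\|\mu)+\ln\E_\mu e^Z$, with $\mu=\Prob_{p,q}$, to the number $Z$ of bad cells of one color for one triple. By part (ii) of the Lemma, the relative entropy is at most $C_0\Phi$. By independence, the last term is at most $(e-1)\epsilon$ per cell. Hence, for every set $X$ of cells,
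\begin{equation}
\sum_{x\in X}b_x\le4\epsilon|X|+2\chi C_0\Phi .
\label{eq:bad}
\end{equation}

Suppose $x$ is good for both triples, with signs $\alpha$ and $\alpha'$. The functions $G^x,\tilde G^x$ have the same values for both, so on every cell $B\subset B_x^+$,
\begin{equation}
\|M^R(\sigma',J)-\alpha\alpha'M^R(\sigma,J)\|_B\le2\tau,
\label{eq:aligned}
\end{equation}
and likewise with tildes. Since the norms in Eq.~(\ref{eq:good}) are at least $4\tau$, \emph{all cells in $B_x^+$ have the same label $\alpha\alpha'$}.

By part (i) of the Lemma, $(\sigma',\tilde J)$ has exactly the law $\Prob_q$ restricted to $\Lambda_{2N}$. Draw the hint $a$ from its conditional law given this pair. Then $\psi=\psi(\tilde J,a)$ satisfies $\E[\psi_u-\tilde M_u^R(\sigma',\tilde J)]^2\le4\epsilon$ for all $u\in\Lambda_N$. Define
\[
\hat U_x=\sgn\bigl\langle\tilde M^R(\sigma,\tilde J),\psi\bigr\rangle_{B_x}.
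\]
If $x$ is good for both triples and $\|\psi-\tilde M^R(\sigma',\tilde J)\|_{B_x}\le\tau$, then $\psi$ is within $3\tau$ of $U_x\tilde M^R(\sigma,\tilde J)$ on $B_x$, and so $\hat U_x=U_x$. Therefore
\begin{equation}
e_x\equiv\Prob(\hat U_x\ne U_x)\le b_x+4\epsilon/\tau^2 .
\label{eq:ex}
\end{equation}
The estimate $\hat U_x$ is a function of $(\sigma,\eta\xi,a)$. Conditioning on $\sigma$ does not change $H(U_T\mid\eta\xi)$, and further conditioning on $a$ lowers it by at most $s$. Part (iii) of the Lemma and Fano's inequality now give, for every set $T$ of cells,
\begin{equation}
\kappa H(U_T)\le C_0\Phi+s+\sum_{x\in T}h(e_x).
\label{eq:key}
\end{equation}

\emph{Step 3: localizing the wall.} A \emph{segment} is a row of at least two consecutive cells parallel to an axis. Its length is the number of cells minus one. It is \emph{cut} if its end cells have different labels. A \emph{witness} is an ensemble together with a deterministic family of $n\ge1$ disjoint segments, of which on average at least $\vartheta n$ are cut. Its \emph{price} is
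\[
\rho=(\Phi+s+1)/n .
\]
Let $\rho_*=\epsilon/(2\chi C_0)$. If $\rho\le\rho_*$ and $|X|\ge n$, Eq.~(\ref{eq:bad}) gives
\begin{equation}
\sum_{x\in X}b_x\le5\epsilon|X| .
\label{eq:bad2}
\end{equation}
A segment of length one is not cut if its first cell is good for both triples. Since $5\epsilon<\vartheta$, \emph{a witness with all lengths equal to one has price greater than $\rho_*$}.

We claim that a witness of price $\rho\le\rho_*$ with lengths at most $K^j$, $j\ge1$, yields a witness of price at most $A\rho$ with lengths at most $K^{j-1}$.

On each segment, mark at most $K+1$ cells, including the ends, with consecutive marks at most $K^{j-1}$ apart. The set $X$ of marked cells satisfies $n\le|X|\le(K+1)n$. By Eqs.~(\ref{eq:ex}) and (\ref{eq:bad2}),
\[
\sum_{x\in X}e_x\le9\epsilon\tau^{-2}|X|=\epsilon_1^2|X| .
\]
Hence $X'=\{x\in X:e_x\le\epsilon_1\}$ omits at most $\delta|X|$ cells of $X$.

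Next we use a greedy form of the pinning lemma\cite{Montanari,RT}. Starting with $T=\emptyset$, add to $T$ a cell $x\in X'$ with $H(U_x\mid U_T)>\delta$ for as long as one exists. At the end $H(U_T)\ge\delta|T|$, so the last term in Eq.~(\ref{eq:key}) is at most $\kappa H(U_T)/2$. Thus
\[
H(U_T)\le(2/\kappa)(C_0\Phi+s).
\]
Notice that neither $K$ nor $\delta$ appears in this bound. Let $\Phi'$ be the cost of the conditioned ensemble $Q(\cdot\mid U_T)$. By Eq.~(\ref{eq:conditioning}),
\[
\E\Phi'\le\Phi+2H(U_T)\le A_0(\Phi+s+1).
\]

Predict each marked label by its most likely value given $U_T$. For $x\in X'$, the error probability is at most $H(U_x\mid U_T)\le\delta$. Let $b$ be the expected number of wrong predictions given $U_T$, and let $n'$ be the number of segments predicted to be cut. Then
\[
\E b\le2\delta|X|\le\vartheta^2n/64,\qquad\E n'\ge\vartheta n-\E b .
\]
Since $n'\le n$, we have $n'\ge\vartheta n/2$ with probability at least $\vartheta/4$. By Markov's inequality, each of the bounds
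\[
b\le\vartheta n/4,\qquad\Phi'\le16A_0(\Phi+s+1)/\vartheta
\]
fails with probability at most $\vartheta/16$. Fix a value of $U_T$ for which all three bounds hold, and pass to the conditioned ensemble.

In each of the $n'$ segments predicted to be cut, choose two consecutive marks with different predicted labels, and keep the segment between them. On average at most $b\le n'/2$ of the new segments are not cut. As $\vartheta\le1/2$, this is a witness. Its price is at most $(2/\vartheta)(16A_0/\vartheta+1)\rho\le A\rho$, which proves the claim.

Iterating the claim $\lceil\log_Kw\rceil$ times, we conclude that every witness with lengths at most $w$ has
\begin{equation}
\rho>\rho_*A^{-\lceil\log_Kw\rceil}\ge\rho_*A^{-1}w^{-1/10}.
\label{eq:price}
\end{equation}

\emph{Step 4: two replicas.} Let $(\sigma,J)\sim\Prob_p$, and draw $\sigma'$ independently from the law of the spins given $J_{\Lambda_{2N}}$. Given $(\sigma,\eta)$, the probability of $f=\sigma\sigma'$ is proportional to $\mu_p(\eta\nabla f)$, which does not involve $\sigma$. This is therefore an ensemble. Its cost is zero, since both $\eta$ and $\eta'$ have the law $\mu_p$.

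Let $w=\lceil(2W+1)/r\rceil$. A cube of $w^D$ cells has side between $2W+1$ and $3W$. Fix at least $(N/4W)^D$ disjoint such cubes in $\Lambda_N$. Choose a direction and two distinct positions in $\{1,\dots,w\}$. On every row of that direction in every cube, take the segment between these positions. This gives $n\ge4^{-D}r^{1-D}N^D/W$ disjoint segments. If $c$ is small enough, the assumed bound on $s$ and Eq.~(\ref{eq:price}) show that they do not form a witness. On average, then, a fraction less than $\vartheta$ of them is cut.

Pick one of the cubes uniformly, and two independent uniform cells $x,y$ in it. Changing one coordinate at a time, we get $\Prob(U_x\ne U_y)\le D\vartheta$. Fix a cube $\mathcal B$ and a cell $y$ for which this bound holds with $x$ uniform in $\mathcal B$. Equations~(\ref{eq:aligned}) and (\ref{eq:bad}), with $\Phi=0$, give
\[
\E\|M^R(\sigma',J)-U_yM^R(\sigma,J)\|_{\mathcal B}^2\le4\tau^2+4(4\epsilon+D\vartheta)\le(4D+8)\vartheta .
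\]
Here $M^R(\sigma',J)$ is a randomized function of $J_{\Lambda_{2N}}$, while $M^R(\sigma,J)$ differs from $M$ by at most $\epsilon$ in mean square. The cube $\mathcal B$ contains a translate of $\Lambda_W$ which is centered in $\Lambda_N$ and fills at least a fraction $2^{-D}$ of $\mathcal B$. Shifting its center to the origin gives $\Delta_p(W,3N)\le C_D\vartheta$. \qed

\subsection{Proof of Theorem \ref{th:local}}

Fix $\theta>0$, and choose $p<q<q'<\pN$ with $q$ regular. Let $\epsilon$ be given by Statement~\ref{th:hint} for $(p,q,\theta)$.

At the level $q'$, take $a=\sigma_{\partial\Lambda_{2N}}$ and $\psi_u=\E_{q'}(\sigma_u\mid J_{\Lambda_{2N}},a)$. This hint has size $O(N^{D-1})$. By Eq.~(\ref{eq:sandwich}), its error is at most $m_{N-1}(q')-m(q')$, which tends to zero. Let $V=\lfloor N^{4/5}\rfloor$, so that $V^{11/10}=o(N)$. Statement~\ref{th:hint} for $(q,q',\epsilon)$, applied with $\lfloor N/4\rfloor$ in place of $N$, gives
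\begin{equation}
\Delta_q\bigl(V,3\lfloor N/4\rfloor\bigr)\le\epsilon\quad\text{for all large }N.
\label{eq:first}
\end{equation}

This provides a much shorter hint at the level $q$. Tile $\Z^D$ by translates of $\Lambda_V$, with a uniformly random offset. On each tile meeting $\Lambda_N$, apply the translate of the function $F$ attaining Eq.~(\ref{eq:first}). For large $N$ this uses only $J_{\Lambda_{2N}}$. Let $a$ record the offset and the optimal sign $\alpha$ of each tile, and let $\psi=\alpha F$ on that tile. Each site has a uniform position in its tile, so the error is at most $\epsilon$ at every $u\in\Lambda_N$. The size of this hint is $O(N^{D/5})$.

Take $N=2W$. Since $D/5<D-11/10$ for $D\ge2$, Statement~\ref{th:hint} for $(p,q,\theta)$ gives $\Delta_p(W,6W)\le\theta$ for all large $W$. \qed

\subsection{Proof of Theorem \ref{th:decode}}

The decoder can add known errors of its own, so by Lemma~\ref{th:frames} we may assume that $p$ is regular. Let it choose $J$ uniformly among the configurations with the observed syndrome. Then $J=\eta z$, where $z$ is a uniform cocycle independent of $\eta$, and it suffices to find the holonomies of $z$. Condition on them, and write $z=z_0\nabla\sigma$ with $z_0$ fixed and $\sigma$ uniform.

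Let $W=4k$, with $k$ a large constant and $L\ge100W$. Choose a product grid of \emph{centers} on the torus, with all spacings between $k$ and $2k$. On the box $x+\Lambda_{6W}$ around a center, write $z_0=\nabla g^x$ and $\sigma^x=\sigma g^x$. On that box, $(\sigma^x,J)$ has the law $\Prob_p$. Let $F^x$ be the translate of the function attaining $\Delta_p(W,6W)$, and let $M^x=M^W(\sigma^x,J)$; both are defined on $x+\Lambda_W$. Let $\alpha_x$ be the sign minimizing the distance between $F^x$ and $\alpha_xM^x$. Call the center $x$ good if
\[
\|F^x-\alpha_xM^x\|_{x+\Lambda_W}\le2^{-D}\sqrt{m(p)}/10,\qquad\|M^x\|_{x+\Lambda_{2k}}\ge\sqrt{m(p)}/2 .
\]
By Theorem~\ref{th:local} and Eqs.~(\ref{eq:sandwich}) and (\ref{eq:lln}), the probability $b$ that a center is bad tends to zero as $k\to\infty$. These events are independent for centers with disjoint boxes $x+\Lambda_{6W}$.

For adjacent centers $x,y$, we have $\sigma^y=z_{xy}\sigma^x$ on the common part of their boxes, with a constant sign $z_{xy}$. The product of $z_{xy}$ along a closed path of the grid equals the product of $z$ along the corresponding lattice path. Thus $\hat z_{xy}=\alpha_x\alpha_yz_{xy}$ is a cocycle on the grid with the same holonomies as $z$. For each grid edge $xy$, oriented in the positive direction, the decoder computes
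\[
\hat J_{xy}=\sgn\langle F^x,F^y\rangle_{x+\Lambda_{2k}} .
\]
On $x+\Lambda_{2k}$ we have $M^y=z_{xy}M^x$. If both centers are good, the errors of $F^x$ and $F^y$ on this cube are at most a fifth of the norm of $M^x$. In that case $\hat J_{xy}=\hat z_{xy}$.

Consider a two-dimensional coordinate plane of the grid, and a fixed set of $\ell$ edges in it. If $\hat J\ne\hat z$ on at least half of them, then at least $\ell/8$ of their at most $2\ell$ endpoints are bad. Each box meets at most $\chi_0=97^2$ boxes of the plane. Hence
\begin{equation}
\Prob(\hat J\ne\hat z\text{ on at least half of the }\ell\text{ edges})\le\nu^\ell,\qquad\nu=4b^{1/(8\chi_0)} .
\label{eq:peierls}
\end{equation}
Fix $k$ so that $\nu\le1/8$.

In the plane, find the cocycle closest to $\hat J$ in Hamming distance. This takes polynomial time by minimum-weight matching\cite{DKLP}. If its holonomies are wrong, the edges where it differs from $\hat z$ contain a non-contractible simple dual cycle, of length $\ell\ge L/2k$. By minimality, $\hat J\ne\hat z$ on at least half of that cycle. For a plane of size $L\times L'$, the probability of this is at most
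\[
\sum_{\ell\ge L/2k}LL'\,4^\ell\nu^\ell\le2LL'\,2^{-L/2k}.
\]
This proves the theorem for $D=2$.

For $D>2$, each plane errs with probability at most $e^{-c_1L}$. For each direction, choose $n\ge c_2L^{D-2}$ parallel planes containing that direction, at mutual distances greater than $12W$, and take the majority vote for the holonomy. The planes err independently, so the failure probability is at most $D(2e^{-c_1L/2})^n$. \qed

\subsection{Proof of Theorem \ref{th:converse}}

Here we view errors as sets of dual edges, added modulo two, so that the syndrome is the boundary $\partial\eta$. Write $\mu=\mu_p$. For a linear space $\mathcal C$ of edge sets and an edge set $\pi$, define the Bhattacharyya coefficient
\[
\beta(\mathcal C,\pi)=\sum_O\sqrt{\mu(O)\,\mu(O+\pi)},
\]
where $O$ runs over the cosets of $\mathcal C$. It does not decrease when $\mathcal C$ is enlarged, and it is multiplicative for pairs $(\mathcal C,\pi)$ with disjoint supports.

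Let $\mathcal R_n$ be the grid $[0,n]\times[1-n,n-1]$, without the vertical edges on its left and right sides. Let $b_n$ be the largest value of $\beta(\mathcal C(\mathcal R_n),\pi)$, where $\mathcal C(\cdot)$ denotes the cycle space and $\pi$ is a left-to-right path in $\mathcal R_n$. We first prove that, with an absolute constant $c_0>0$,
\begin{equation}
b_n\ge c_0n^{-8}\quad\text{for all }n\ge1\text{ and }p\ge\pN .
\label{eq:bn}
\end{equation}
Since $b_n$ is continuous in $p$, we may assume $m(p)=0$.

\emph{Step 1: large cycles.} Fix $B=\Lambda_\ell$, with $\ell\ge n$. Let $\mathcal F'$ be generated by the spins outside $\Lambda_R$ and by all couplings except $J_B$. The vector $\bigl(\E[\sigma_0{\bf1}_{J_B=j}\mid\mathcal F']\bigr)_j$ has expected $1$-norm $\E|M_0^R|$, which tends to zero as $R\to\infty$. It is the image of $\bigl(\E[\sigma_0{\bf1}_{\nabla\sigma_B=x}\mid\mathcal F']\bigr)_x$ under the invertible noise matrix. Consequently $\E(\sigma_0\mid\mathcal F_0^R,\nabla\sigma_B)\to0$ in mean. An independent sample $\sigma'$ given these data therefore has $\Prob(\sigma_0'\ne\sigma_0)\to1/2$.

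Let $\mathcal G$ be the graph dual to the edges which touch $\Lambda_R$ but do not lie in $B$. Its cycles are exactly the boundaries of those subsets of $\Lambda_R$ which contain $B$ or avoid it. Thus the errors $\eta,\eta'\subseteq\mathcal G$ of the two samples have the joint law
\[
\mu(\eta)\mu(\eta')\,{\bf1}_{\partial\eta=\partial\eta'}/Z(\partial\eta),\qquad Z(S)\equiv\mu(\partial\eta=S).
\]
If $\sigma'_0\ne\sigma_0$, then $\eta+\eta'$ contains a simple cycle surrounding $B$.

\emph{Step 2: switching.} For $\mathcal C\subseteq\mathcal C(\mathcal G)$ and $\pi\subseteq\mathcal G$, we claim that
\begin{equation}
\Prob(\eta+\eta'\text{ contains an element of }\pi+\mathcal C)\le2\sqrt{\beta},\qquad\beta=\beta(\mathcal C,\pi).
\label{eq:switch}
\end{equation}
We use the usual exchange of edges between two configurations\cite{Aizenman,JS}. Add to both $\eta$ and $\eta'$ the first such element, in some fixed order. This map preserves $\eta+\eta'$, so it is injective. It also preserves $\mu(\eta)\mu(\eta')$. Hence, for a coset $O$ with syndrome $S$, the probability that the event occurs and $\eta\in O$ is at most
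\[
\min\Bigl\{\mu(O),\ \mu(O+\pi)\,\frac{Z(S+\partial\pi)}{Z(S)}\Bigr\}.
\]
The cosets for which the last ratio exceeds $1/\beta$ have total probability at most $\beta$. For the others, bound the minimum by the geometric mean; their sum is at most $\sqrt\beta$. This proves Eq.~(\ref{eq:switch}).

\emph{Step 3: counting.} Tile the dual lattice by $n\times n$ squares. A simple cycle surrounding $B$ visits a connected set of $k\ge\ell/n$ squares. As the cycle surrounds the origin, there are at most $C^k$ possible sets, with an absolute constant $C$. In each set, fix $j=\lceil k/16\rceil$ squares whose coordinates agree modulo four.

From a vertex of the cycle in each of these squares, follow the cycle until it first reaches $\ell^\infty$ distance $n$. The final part of this path crosses a rotated and translated copy of $\mathcal R_n$. The $j$ copies are disjoint. For each square, there are at most $16n^4$ choices of the copy and of the two ends of the crossing. Once these are chosen, the possible unions of crossings lie in one coset of the sum of the cycle spaces of the copies, intersected with $\mathcal G$. Thus Eq.~(\ref{eq:switch}) applies with $\beta\le b_n^j$. Letting $R\to\infty$, we get
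\[
\frac12\le\sum_{k\ge\ell/n}2C^k\bigl(16n^4\sqrt{b_n}\bigr)^{\lceil k/16\rceil}.
\]
Since $\ell$ is arbitrarily large, $16n^4\sqrt{b_n}>(2C)^{-16}$. This is Eq.~(\ref{eq:bn}).

\emph{Step 4: closing the path.} Let $n=\lfloor L/2\rfloor$. On the torus, join an optimal path in $\mathcal R_n$ to its mirror image in the right side of $\mathcal R_n$, adding one horizontal edge if $L$ is odd. The result is a cycle $\pi$ which winds once around the torus. Let $\mathcal C$ be the sum of the cycle spaces of the two edge-disjoint rectangles; it consists of trivial cycles. By multiplicativity, $\beta(\mathcal C,\pi)\ge2\sqrt{p(1-p)}\,b_n^2$. If $\eta$ is known modulo the span of $\mathcal C$ and $\pi$, the best guess of its $\mathcal C$-coset is wrong with probability
\[
\varepsilon=\tfrac12\sum_O\min\{\mu(O),\mu(O+\pi)\}\ge\tfrac14\beta(\mathcal C,\pi)^2\ge p(1-p)\,c_0^4L^{-32},
\]
where the first inequality is Cauchy--Schwarz.

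The torus contains $\lfloor L'/L\rfloor$ disjoint translates of this construction. Reveal $\eta$ modulo the span of all of them, which includes revealing the syndrome. The class of $\eta$ is then determined by the parity of $\lfloor L'/L\rfloor$ independent bits, each with optimal error probability $\varepsilon$. The best guess of this parity is wrong with probability $\frac12[1-(1-2\varepsilon)^{\lfloor L'/L\rfloor}]$. \qed

\subsection{Proof of Corollary \ref{th:sync}}

Let $p>\pN$ and $v\notin u+\Lambda_R$. The observations $Y$ involving a site of $u+\Lambda_R$ have total squared signal at most $\lambda|\Lambda_R|$. By Pinsker's inequality, replacing them by pure noise changes the joint law by at most $\frac12(\lambda|\Lambda_R|)^{1/2}$ in total variation. After the replacement, $\sigma_v$ and all observations are functions of $\mathcal F_u^R$ and of independent noise. Every estimator $S\in[-1,1]$ therefore satisfies
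\[
\E[S\sigma_u\sigma_v]\le\sqrt{m_R(p)}+\sqrt{\lambda|\Lambda_R|}.
\]
Take $S$ to be the conditional expectation of $\sigma_u\sigma_v$. Since $m_R(p)\to0$, we get $p_{\rm s}\le\pN$ and, with $\lambda=0$, $\tilde p_{\rm s}\le\pN$.

The reverse inequalities follow from the algorithm, which we now construct. After adding noise, we may assume that $p<\pN$ is regular. Use the construction in the proof of Theorem~\ref{th:decode}, with $\sigma^x=\sigma$, so that $\hat z=\nabla\alpha$. As centers, take the points $x$ of a uniformly shifted copy of $k\Z^D$ for which $x+\Lambda_{6W}\subseteq\Lambda_L$. Below, $o(1)$ refers to $k\to\infty$, uniformly in $L$ and in the sites.

Each coordinate plane of this grid is a rectangle whose sides differ by at most one. In each plane, find by matching the coboundary closest to $\hat J$. If it gives the wrong value of $\alpha_x\alpha_y$, then some minimal cut separating $x$ from $y$ has $\hat J\ne\hat z$ on at least half of its $\ell$ edges. Such a cut is a simple dual cycle, or a dual path with both ends on the boundary, and it lies within $O(\ell)$ grid steps of $x$ or of $y$. There are $O(\ell^24^\ell)$ of them, so by Eq.~(\ref{eq:peierls}) the error probability is $o(1)$. Changing one coordinate at a time, we obtain for any two centers an estimate $\hat\alpha_{xy}$ equal to $\alpha_x\alpha_y$ with probability $1-o(1)$.

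Set $L_0=7W$. For $u,v$ as in the statement, let $x,y$ be the centers with $u-x$ and $v-y$ in $\{0,\dots,k-1\}^D$. Because the shift is uniform, Theorem~\ref{th:local} and Eq.~(\ref{eq:sandwich}) give $\E(F_u^x-\alpha_xM_u^W)^2=o(1)$, and likewise for $v$. Let $S_{uv}$ be a random sign with mean $\hat\alpha_{xy}F_u^xF_v^y$. Since $\sigma_uM_u^W$ and $\sigma_vM_v^W$ are independent,
\[
\E[S_{uv}\sigma_u\sigma_v]=m_W(p)^2+o(1)\ge m(p)^2/2
\]
for large enough $k$. \qed

\begin{thebibliography}{99}

\bibitem{DKLP} E. Dennis, A. Kitaev, A. Landahl, and J. Preskill, ``Topological quantum memory,'' J. Math. Phys. \textbf{43}, 4452 (2002).

\bibitem{Nishimori} H. Nishimori, ``Internal energy, specific heat and correlation function of the bond-random Ising model,'' Prog. Theor. Phys. \textbf{66}, 1169 (1981).

\bibitem{WHP} C. Wang, J. Harrington, and J. Preskill, ``Confinement-Higgs transition in a disordered gauge theory and the accuracy threshold for quantum memory,'' Ann. Phys. \textbf{303}, 31 (2003).

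\bibitem{PPV} F. Parisen Toldin, A. Pelissetto, and E. Vicari, J. Stat. Phys. \textbf{135}, 1039 (2009).

\bibitem{HPPV} M. Hasenbusch, F. Parisen Toldin, A. Pelissetto, and E. Vicari, Phys. Rev. B \textbf{76}, 184202 (2007).

\bibitem{WP} M. Woolls and L. P. Pryadko, ``Homology-changing percolation transitions on finite graphs,'' arXiv:2011.02603.

\bibitem{LP} J. L. Lebowitz and C.-E. Pfister, ``Surface tension and phase coexistence,'' Phys. Rev. Lett. \textbf{46}, 1031 (1981).

\bibitem{GM} G. R. Grimmett and J. M. Marstrand, ``The supercritical phase of percolation is well behaved,'' Proc. R. Soc. Lond. A \textbf{430}, 439 (1990).

\bibitem{Bodineau} T. Bodineau, ``Slab percolation for the Ising model,'' Probab. Theory Relat. Fields \textbf{132}, 83 (2005).

\bibitem{DERST} S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov, and V. Tassion, ``Supercritical sharpness of percolation,'' arXiv:2603.03257.

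\bibitem{GKPPS} T. S. Gunaratnam, D. Krachun, C. Panagiotis, R. Panis, and F. Severo, ``Supercritical sharpness for the random cluster representation of real-valued spin models,'' arXiv:2608.18045.

\bibitem{KP} A. A. Kovalev and L. P. Pryadko, ``Fault tolerance of quantum low-density parity check codes with sublinear distance scaling,'' Phys. Rev. A \textbf{87}, 020304(R) (2013).

\bibitem{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly, and N. Srivastava, ``Group synchronization on grids,'' arXiv:1706.08561.

\bibitem{ElAlaoui} A. El Alaoui, ``Efficient $\Z_2$ synchronization on $\Z^d$ under symmetry-preserving side information,'' arXiv:2106.02111.

\bibitem{HM} T. Horiguchi and T. Morita, ``Existence of the ferromagnetic phase in a random-bond Ising model on the square lattice,'' J. Phys. A \textbf{15}, L75 (1982).

\bibitem{EAM} A. El Alaoui and A. Montanari, ``On the computational tractability of statistical estimation on amenable graphs,'' arXiv:1904.03313.

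\bibitem{AG} R. Ahlswede and P. G\'acs, ``Spreading of sets in product spaces and hypercontraction of the Markov operator,'' Ann. Probab. \textbf{4}, 925 (1976).

\bibitem{Marton} K. Marton, ``A simple proof of the blowing-up lemma,'' IEEE Trans. Inf. Theory \textbf{32}, 445 (1986).

\bibitem{LHV} J. Liu, R. van Handel, and S. Verd\'u, ``Second-order converses via reverse hypercontractivity,'' Math. Stat. Learn. \textbf{2}, 103 (2019).

\bibitem{BT} I. Benjamini and V. Tassion, ``Homogenization via sprinkling,'' Ann. Inst. H. Poincar\'e Probab. Stat. \textbf{53}, 997 (2017).

\bibitem{Montanari} A. Montanari, ``Estimating random variables from random sparse observations,'' Eur. Trans. Telecommun. \textbf{19}, 385 (2008).

\bibitem{RT} P. Raghavendra and N. Tan, ``Approximating CSPs with global cardinality constraints using SDP hierarchies,'' in \emph{Proc. SODA} (2012), p.~373.

\bibitem{Aizenman} M. Aizenman, ``Geometric analysis of $\phi^4$ fields and Ising models,'' Commun. Math. Phys. \textbf{86}, 1 (1982).

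\bibitem{JS} M. Jerrum and A. Sinclair, ``Polynomial-time approximation algorithms for the Ising model,'' SIAM J. Comput. \textbf{22}, 1087 (1993).

\end{thebibliography}

\end{document}
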